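\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bcal}{\mathcal B}
\newcommand{\hcal}{\mathcal H}
\newcommand{\pcal}{\mathcal P}
\newcommand{\qcal}{\mathcal Q}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Periods of eigenfunctions on Anosov manifolds]{Geodesic quadrilaterals and periods of eigenfunctions on Anosov manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold with Anosov geodesic flow and let $H\subset M$ be a smooth submanifold of codimension $k\ge1$. We prove that the normalized Laplace eigenfunctions satisfy
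$$\int_H\phi_j\,dV_H=O\big(\lambda_j^{\frac{k-1}{2}}/\sqrt{\log\lambda_j}\big),$$
with no hypothesis on the shape of $H$ or on the curvature of $M$. This proves a conjecture of Canzani and Galkowski, whose main case is that of a hypersurface in dimension at least three. The estimate holds on spectral windows of width $1/\log\lambda$, where it is sharp, and it extends to Fourier coefficients along ladders of slope $c<1$. The proof shows that if too many geodesics returned to $H$ in the prescribed directions, they would form large closed quadrilaterals with alternately stable and unstable sides. Such quadrilaterals do not exist in a Gromov hyperbolic space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(M,g)$ is a smooth closed Riemannian manifold of dimension $n\ge2$. We put $P=\sqrt{-\Delta}$ and fix an orthonormal basis of eigenfunctions,
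$$P\phi_j=\lambda_j\phi_j,\qquad \int_M\phi_i\overline{\phi_j}\,dV_M=\delta_{ij}.$$
The geodesic flow on $S^*M$ is denoted by $G^t$. Given a compact embedded submanifold $H\subset M$ of codimension $k\ge1$, we study the integrals
\begin{equation}\label{PERIOD}
\int_H w\,e^{-i\lambda f}\phi_j\,dV_H,\qquad w\in C^\infty(H),\quad f\in C^\infty(H;\R),\quad |df|<1,
\end{equation}
for $\lambda_j$ close to $\lambda$. When $f=0$ they are the \emph{periods} of $\phi_j$ over $H$. When $|df|=c$ is constant, they are Fourier coefficients of $\phi_j|_H$ at tangential frequency $c\lambda$, that is, on the ladder of slope $c$ studied by Wyman, Xi and Zelditch \cite{WXZ22}.

Periods were first estimated for closed geodesics on hyperbolic surfaces, by Good \cite{Go83} and Hejhal \cite{He82}. For general $(M,H)$, Zelditch \cite{Ze92} proved the Kuznecov formula
\begin{equation}\label{KUZ}
\sum_{\lambda_j\le\lambda}\Big|\int_Hw\phi_j\,dV_H\Big|^2=C_{n,k}\|w\|_{L^2(H)}^2\lambda^k+O(\lambda^{k-1}).
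\end{equation}
Its remainder bounds each period by $O(\lambda_j^{(k-1)/2})$, and this bound is attained on round spheres. Canzani and Galkowski conjectured that it improves by a factor $\sqrt{\log\lambda_j}$ for \emph{every} $H$ as soon as $G^t$ is Anosov \cite[discussion following Theorem 4]{CG23}. We prove their conjecture.

\subsection*{Kuznecov sums on logarithmic windows}

The main result bounds the increments of the Kuznecov sum over intervals of length $1/\log\lambda$.

\begin{theorem}\label{MAIN}
Assume that $G^t$ is Anosov. Let $H\subset M$ be a compact embedded submanifold of codimension $k\ge1$, and let $f\in C^\infty(H;\R)$ satisfy $|df|<1$. There is a constant $C$ such that, for every $w\in C^\infty(H)$ and all $\lambda\ge\lambda_0(w)$,
$$\sum_{j:\,|\lambda_j-\lambda|\le1/\log\lambda}\Big|\int_Hw\,e^{-i\lambda f}\phi_j\,dV_H\Big|^2\le C\|w\|_\infty^2\,\frac{\lambda^{k-1}}{\log\lambda}.$$
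The constants $C$ and $\lambda_0(w)$ are locally uniform in $f\in C^\infty(H)$.
\end{theorem}

The case of interest is $k=1$ and $n\ge3$. To our knowledge, even the bound $o(1)$ for the periods over an arbitrary hypersurface was unknown there in variable negative curvature. Earlier results are reviewed in Section \ref{RELATED}.

\subsection{Individual eigenfunctions and quasimodes}

The conjecture was stated in \cite{CG23} in the following form. Here $\|v\|_{H_h^s}=\|(1+h^2P^2)^{s/2}v\|_{L^2}$.

\begin{corollary}\label{CONJ}
Assume that $G^t$ is Anosov and let $H$ be as above. There is a constant $C$ such that for $w\in C^\infty(H)$, $0<h<h_0(w)$ and $v\in H^{(k+1)/2}(M)$,
$$\Big|\int_Hwv\,dV_H\Big|\le Ch^{\frac{1-k}{2}}\|w\|_\infty\Big(\frac{\|v\|_{L^2}}{\sqrt{\log h^{-1}}}+\frac{\sqrt{\log h^{-1}}}{h}\|(h^2P^2-1)v\|_{H_h^{(k-3)/2}}\Big).$$
In particular $\int_Hw\phi_j\,dV_H=O(\lambda_j^{(k-1)/2}/\sqrt{\log\lambda_j})$.
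\end{corollary}

If the eigenfunctions of $H$ are exponentials, we also control all Fourier coefficients away from the edge $c=1$.

\begin{corollary}\label{FOURIER}
Assume that $G^t$ is Anosov and that $H$, with its induced metric, is a flat torus (for instance, a closed curve). Fix $c<1$. Then, uniformly over the characters $e^{i\xi\cdot y}$ of $H$ with $|\xi|\le c\lambda_j$,
$$\int_H\phi_j(y)e^{-i\xi\cdot y}\,dV_H(y)=O\big(\lambda_j^{\frac{k-1}2}/\sqrt{\log\lambda_j}\big).$$
\end{corollary}

\subsection{Geometric objects: returns and quadrilaterals}

In \cite{WXZ22}, thin sums of squared Fourier coefficients are read off from a trace depending on a time $t$. The size of the trace is governed by the geodesic arcs which meet $H$ at the prescribed angle at both ends and close up into \emph{bi-angles}. Under a cleanliness hypothesis, only families of maximal dimension contribute at top order, and their absence improves the remainder. Our sums are similarly governed by returning arcs, up to times of order $\log\lambda$. Since nothing is assumed about $H$, we measure a family of arcs by its volume instead of its dimension, and we must prove that the volume is small.

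The geodesics leaving $H$ with tangential momentum $df$ are, locally, the gradient lines of a function $u$ with $|du|=1$. For any such $u$ put
$$\ell(x)=(x,du_x)\in S^*M,\qquad \Phi_t(x)=\pi G^t\ell(x),\qquad J_t(x)=|\det d\Phi_t(x)|,$$
where $\pi:S^*M\to M$ is the projection. A \emph{return} is a point $x$ for which $G^t\ell(x)$ is very close to the image of $\ell$. Distances in $S^*M$ refer to the Sasaki metric.

\begin{theorem}\label{RETURNS}
Assume that $G^t$ is Anosov, and let $u$ be a smooth solution of $|du|=1$ near a point of $M$. That point has a compact neighborhood $\bcal$ with the following property. There is $m>0$ such that for all large $t$ the set
$$E_t=\{x\in\bcal:\ d(G^t\ell(x),\ell(\bcal))\le e^{-mt},\ \ J_t(x)\ge t^{-4}\}$$
has volume at most $t^{-4}$.
\end{theorem}

The obstruction to returns is global. By a \emph{quadrilateral} we mean four geodesics $\gamma_{ab}$, $a,b\in\{0,1\}$, in the universal cover $\wt M$, such that
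$$d(\gamma_{a0}(s),\gamma_{a1}(s))\to0\ \ (s\to-\infty),\qquad d(\gamma_{0b}(s),\gamma_{1b}(s))\to0\ \ (s\to+\infty).$$
Since $\wt M$ is Gromov hyperbolic, two adjacent sides of a quadrilateral cannot both be long. We show that a failure of Theorem \ref{RETURNS} would produce approximate quadrilaterals with two long adjacent sides.

\subsection{Outline of the proof and further results}

The link between Theorems \ref{RETURNS} and \ref{MAIN} is the decay of autocorrelations of WKB states.

\begin{theorem}\label{CORR}
Let $u$ and $\bcal$ be as in Theorem \ref{RETURNS}, and let $\bcal_0$ be a compact subset of the interior of $\bcal$. There are $C,\epsilon>0$ with the following property. If the functions $b_\lambda$ are supported in $\bcal_0$ and bounded in $C^\infty$, and $\Psi_\lambda=b_\lambda e^{i\lambda u}$, then
$$|\langle e^{-itP}\Psi_\lambda,\Psi_\lambda\rangle|\le C\|b_\lambda\|_\infty^2(1+|t|)^{-2}+O(\lambda^{-\infty}),\qquad |t|\le\epsilon\log\lambda.$$
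\end{theorem}

All the spectral statements are deduced from Theorem \ref{RETURNS} in Section \ref{REDUCTION}. That theorem is proved by contradiction, in four steps.

In Section \ref{SPLITTING} we show that along a returning geodesic, the tangent space of the propagated wave front is nearly the sum of an unstable and a stable subspace. In Section \ref{THICKSECT} we select a time $s_0$ and a set of returns which is thick in both of these directions, at all scales. Section \ref{REGULARITY} contains the main estimate: along the selected returns the wave front has bounded derivatives at time $s_0$, although the obvious bounds grow exponentially. In Section \ref{QUAD} we use these bounds to close up small quadrilaterals to high order, and we chain them into a large one.

\subsection{Related results and problems}\label{RELATED}

\subsubsection{Earlier estimates}
For $k=n$ the logarithmic gain is due to B\'erard \cite{Be77} and Bonthonneau \cite{Bo17}. For geodesics on negatively curved surfaces, Chen and Sogge \cite{CS15} obtained $o(1)$, and Sogge, Xi and Zhang \cite{SXZ17} obtained the logarithmic gain. Wyman and Xi \cite{WX21} treated Fourier coefficients on surfaces.

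In higher dimensions, Wyman \cite{Wy20} proved the logarithmic gain for $k\ge2$ in negative curvature, and for hypersurfaces whose second fundamental form differs enough from that of the tangent horospheres. Canzani and Galkowski \cite{CG23} proved Corollary \ref{CONJ} for surfaces, for $k>\frac{n+1}2$, for geodesic spheres and horospheres, and, assuming also nonpositive curvature, when $k\ge2$ or $H$ is totally geodesic. They also proved it whenever no tangent space of $SN^*H$ is the sum of a nonzero stable and a nonzero unstable subspace. This is the configuration we have to deal with. For arbitrary $H$ in constant negative curvature they obtained $o(\lambda^{(k-1)/2})$ in \cite{CG19}. Little-$o$ improvements under dynamical or genericity hypotheses are given in \cite{WX23,KWX25}.

\subsubsection{Sources of the method}
Besides the splitting condition of \cite{CG19,CG23}, we borrow several ideas. Geodesic quadrilaterals enter the study of periods in \cite{CS15,SXZ17}, through the Gauss--Bonnet theorem. The failure of our quadrilaterals to close is measured by the cross ratio used by Otal \cite{Ot90}. The choice of $s_0$ is an entropy pigeonholing of the kind used in \cite{Ho14}. The contraction of top-order derivatives under expansion goes back to Yomdin \cite{Yo87}. Recovering smoothness from smoothness along two transverse families is the principle of Journ\'e's lemma \cite{Jo88}.

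\subsubsection{Recurrent directions}
In \cite{CG19} it is conjectured that the recurrent directions in $SN^*H$ have measure zero when $G^t$ is Anosov, which would imply the little-$o$ bound. We do not prove this geometric conjecture. Theorem \ref{RETURNS} says nothing about returns with very small Jacobian, which are harmless for periods.

\section{Sharpness of the estimates}

\subsection{Logarithmic windows}
Let $f=0$ and $w\ne0$. The interval $[\lambda,2\lambda]$ is covered by $O(\lambda\log\lambda)$ windows of the kind in Theorem \ref{MAIN}. By \eqref{KUZ}, one of them carries a sum of size at least $c\lambda^{k-1}/\log\lambda$. So the theorem is sharp for every pair $(M,H)$. We do not expect it to be sharp for individual eigenfunctions.

\subsection{Flat tori}
On $\R^n/2\pi\Z^n$ the eigenfunctions $e^{ijx_1}$ are constant on $H=\{x_1=0\}$. For hypersurfaces, therefore, the Anosov hypothesis cannot be replaced by nonpositive curvature or by the absence of conjugate points.

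\subsection{A hyperbolic model with too many returns}
Let $X$ generate the suspension flow of a hyperbolic element of $SL(2,\Z)$ on its mapping torus $\Sigma$, and let $s:\Sigma\to\R/\Z$ be the time coordinate. The Hamiltonian $\xi(X)$ generates a contact flow on $\{\xi(X)=1\}\subset T^*\Sigma$. The graph of $ds$ is a compact invariant Lagrangian submanifold and a hyperbolic set. Each of its points returns, with Jacobian one. So hyperbolicity and the contact structure near the returning orbits do not imply Theorem \ref{RETURNS}, and a global argument is needed. Invariant Lagrangians of this kind cause scarring for quantized toral automorphisms \cite{Ke10}.

\section{Reduction to returns: proof of Theorems \ref{MAIN} and \ref{CORR}}\label{REDUCTION}

In this section we assume Theorem \ref{RETURNS}. We use repeatedly that the derivatives of order $j$ of $G^t$ are $O(e^{C_j|t|})$.

\subsection{Proof of Theorem \ref{CORR}}
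The estimate is trivial for bounded $t$ and symmetric under $t\mapsto-t$. So let $t$ be large, and put $\eta=e^{-m_1t}$ with $m_1$ a large constant. Define
\begin{align*}
Z_1&=\{x\in\bcal_0:\ d(G^t\ell(x),\ell(\bcal))\le\tfrac12e^{-mt},\ J_t(x)\ge2t^{-4}\},\\
Z_2&=\Phi_t\big(\{x\in\bcal_0:\ J_t(x)\le2t^{-4}\}\big).
\end{align*}
The $2\eta$-neighborhood of $Z_1$ lies in $E_t$, so it has volume at most $t^{-4}$.

The $2\eta$-neighborhood of $Z_2$ has volume $O(t^{-4})$. To see this, cover $\bcal_0$ by $O(\sigma^{-n})$ cubes of side $\sigma=\eta^{2/3}$. If a cube contains a point with $J_t\le2t^{-4}$, its image lies within $e^{Ct}\sigma^2\le\eta$ of a parallelepiped of volume $O(t^{-4}\sigma^n)$ with sides $O(e^{Ct}\sigma)$. The $3\eta$-neighborhood of this parallelepiped has volume $O(\sigma^n(t^{-4}+e^{Ct}\eta^{1/3}))$, which suffices.

Choose $0\le\chi_i\le1$ equal to $1$ on the $\eta$-neighborhood of $Z_i$, supported in its $2\eta$-neighborhood, with $|\partial^\alpha\chi_i|\le C_\alpha\eta^{-|\alpha|}$. Then $\|\chi_i\Psi_\lambda\|\le C\|b_\lambda\|_\infty t^{-2}$. It remains to show that
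\begin{equation}\label{DISJ}
\langle e^{-itP}(1-\chi_1)\Psi_\lambda,(1-\chi_2)\Psi_\lambda\rangle=O(\lambda^{-\infty}).
\end{equation}
By construction, $d(G^t\ell(x),\ell(y))\ge\eta$ for $x\in\supp(1-\chi_1)b_\lambda$ and $y\in\supp(1-\chi_2)b_\lambda$. For $\epsilon$ small we have $\eta\ge\lambda^{-1/10}$. By stationary phase, $(1-\chi_i)\Psi_\lambda$ is then reproduced up to $O(\lambda^{-\infty})$ by a semiclassical operator $A_i$ of class $S_{1/5}$, whose symbol is supported within $O(\lambda^{-1/5})$ of $\ell(\supp(1-\chi_i)b_\lambda)$. Egorov's theorem in logarithmic time \cite[Theorem 11.12]{Zw12}, \cite[Proposition 3.9]{DG14} states that for $\epsilon$ small, $e^{-itP}A_1e^{itP}$ is, up to $O(\lambda^{-\infty})$, an operator of class $S_{1/4}$ with symbol supported in the $G^t$-image of the support of the symbol of $A_1$. For $\epsilon$ small this image is disjoint from the support of the symbol of $A_2$. This gives \eqref{DISJ}. \qed

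\subsection{Proof of Theorem \ref{MAIN}}
Take $\chi\in\mathcal S(\R)$ with $\chi(0)=1$ and $\supp\hat\chi\subset(\delta,2\delta)$, where $\delta>0$ is small. By \cite[Lemma 5.1.3]{So17}, the kernel of $\chi(\lambda-P)$ is
$$\lambda^{\frac{n-1}2}e^{i\lambda d(x,y)}a_\lambda(x,y)+O(\lambda^{-\infty}),$$
where $a_\lambda$ is bounded in $C^\infty$ and supported where $d(x,y)$ is comparable to $\delta$. Hence
$$\Psi:=\lambda^{-\frac{k-1}2}\chi(\lambda-P)\big(\overline we^{i\lambda f}\delta_H\big)=\lambda^{\frac{n-k}2}\int_He^{i\lambda(d(x,y)+f(y))}a_\lambda\overline w\,dV_H(y)+O(\lambda^{-\infty}).$$
It suffices to show that $\|\mathbf 1_{\{|\lambda-P|\le1/\log\lambda\}}\Psi\|^2\le C\|w\|_\infty^2/\log\lambda$.

At a critical point in $y$, the Hessian of the phase is at least $(1-|df|^2)/d(x,y)-O(1)$, which is positive for small $\delta$. The critical value $u(x)$ satisfies $du=d_xd(x,y)$, so $|du|=1$. By a partition of unity and stationary phase, $\Psi$ is, up to $O(\lambda^{-\infty})$, a finite sum of states $\Psi_\lambda=b_\lambda e^{i\lambda u}$ to which Theorem \ref{CORR} applies. The phases and the sets $\bcal_0$ do not depend on $w$, and $\|b_\lambda\|_\infty\le C\|w\|_\infty+O(\lambda^{-1})$.

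Take $\varrho\in\mathcal S(\R)$ with $\varrho\ge\mathbf 1_{[-1,1]}$ and $\supp\hat\varrho\subset(-1,1)$, and put $T=\epsilon\log\lambda$ with $\epsilon\le1$. For each of these states,
$$\|\mathbf 1_{\{|\lambda-P|\le1/T\}}\Psi_\lambda\|^2\le\frac1{2\pi T}\int\hat\varrho(t/T)e^{it\lambda}\langle e^{-itP}\Psi_\lambda,\Psi_\lambda\rangle\,dt\le\frac{C\|b_\lambda\|_\infty^2}{T}+O(\lambda^{-\infty}).$$
This is the required bound. The proof of Theorem \ref{RETURNS} below uses only bounds on finitely many derivatives of $u$ and the open condition \eqref{CONE}. So all constants are locally uniform in $u$, and hence in $f$. \qed

\subsection{Proof of Corollaries \ref{CONJ} and \ref{FOURIER}}
Put $\lambda=1/h$, $a_j=\int_Hw\phi_j\,dV_H$, and
$$\omega_j=(\log\lambda)^{-1}+\lambda^2(\log\lambda)(h^2\lambda_j^2-1)^2(1+h^2\lambda_j^2)^{\frac{k-3}2}.$$
By the Cauchy--Schwarz inequality, Corollary \ref{CONJ} follows from $\sum|a_j|^2/\omega_j\le C\|w\|_\infty^2\lambda^{k-1}$. For $\lambda/2\le\lambda_j\le2\lambda$ we have $\omega_j\ge c(1+(\lambda_j-\lambda)^2\log^2\lambda)/\log\lambda$, and we sum Theorem \ref{MAIN} over consecutive windows. For the other $j$ we have $\omega_j\ge c\lambda^2(1+h\lambda_j)^{k+1}$, so by \eqref{KUZ} they contribute $O_w(\lambda^{k-2})$.

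For Corollary \ref{FOURIER}, choose a cutoff $\chi$ in a flat chart of $H$, equal to $1$ near $y=0$, with $0\le\chi\le1$ and $|y||d\chi|\le1-c$. The functions $f=\chi(y)\,\xi\cdot y/\lambda_j$ lie in a compact subset of $\{|df|<1\}\subset C^\infty(H)$. Apply Theorem \ref{MAIN} with a partition of unity on $H$. \qed

\section{Splitting along returning geodesics}\label{SPLITTING}

The rest of the article proves Theorem \ref{RETURNS}. We fix $m$ very large, suppose that $\Vol(E_t)>t^{-4}$ along a sequence $t\to\infty$, and derive a contradiction.

\subsection{Notation}
Constants $C,c>0$ never depend on $t$. Two orders of differentiation $K$ and $K'$ will be used. They are fixed in \eqref{KDEF} and in Section \ref{DOUBLING}, and $m$ is chosen after them. A quantity is \emph{negligible} if it is $O(e^{-m't})$, where $m'$ can be made as large as we like by increasing $m$. Multiplication by $e^{Ct}$ preserves this property.

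Choose continuous inner products on the unstable and stable bundles $E^u,E^s$, and constants $0<\kappa\le\Lambda$, such that for $s\ge0$
$$\|dG^{-s}|_{E^u}\|\le e^{-2\kappa s},\qquad\|dG^s|_{E^s}\|\le e^{-2\kappa s},\qquad\|dG^{\pm s}\|\le Ce^{\Lambda s}.$$
The contact form pulls back under $\ell$ to $du$, so $V=d\ell(\ker du)$ is a Lagrangian subspace of $E^u\oplus E^s$. After multiplying the norm on $E^s$ by a generic constant, the form $Q(v)=|v^u|^2-|v^s|^2$ is nondegenerate on $V$ at the given point. Let $(n_+,n_-)$ be its signature, so that $n_++n_-=n-1$. On a small closed box $\bcal'$ around the point there are coordinates $(y_+,y_-,u)\in\R^{n_+}\times\R^{n_-}\times\R$ such that
\begin{equation}\label{CONE}
\pm Q\ \text{ is positive definite on the span of }\ d\ell(\partial/\partial y_\pm).
\end{equation}
We take for $\bcal$ a smaller concentric box.

A \emph{$\pm$disc} is a subset of $\bcal'$ on which $(y_\mp,u)$ is constant. A \emph{$\pm$slab} is a subset on which $(y_\mp,u)$ ranges over one cube of a fixed grid of side $e^{-mt}$. We follow $\ell$ forward from time $0$ and backward from time $t$:
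$$\ell_s^+=G^s\circ\ell,\qquad\ell_s^-=G^{s-t}\circ\ell\qquad(0\le s\le t).$$
For $x,x'$ in the same $+$slab, respectively $-$slab, put
$$d_s^+(x,x')=\max_{0\le s'\le s}d(\ell^+_{s'}x,\ell^+_{s'}x'),\qquad d_s^-(x,x')=\max_{s\le s'\le t}d(\ell^-_{s'}x,\ell^-_{s'}x').$$
Points in different slabs are at infinite distance. The corresponding open balls are denoted $B_s^\pm(x,r)$. Every statement below about the sign $+$ has a counterpart for the sign $-$, obtained by reversing time.

By \eqref{CONE}, the tangent vectors to the image of a $+$disc under $\ell_s^+$ make an angle $O(e^{-\kappa s})$ with $E^u$, and $dG^{-j}$ contracts them by $Ce^{-\kappa j}$ for $0\le j\le s$. The same contraction holds for nearby pairs of points.

\begin{lemma}\label{CONTRACT}
There is $\epsilon_0>0$ such that if $d_s^+(x,x')\le\epsilon_0$ and $s'\le s$, then, up to a negligible error,
$$d_{s'}^+(x,x')\le Ce^{-\kappa(s-s')}d_s^+(x,x').$$
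\end{lemma}

\begin{proof}
We may move $x'$ negligibly to the disc through $x$. In the exponential chart at $\ell_j^+x$, write $\ell_j^+x'=v^0+v^u+v^s$, with $v^0$ along the flow. If $\bcal'$ is small, then $|v^0|+|v^s|\le2|v^u|$ at $j=0$. As long as $|v|\le C\epsilon_0$, the time-one map preserves this inequality and multiplies $|v^u|$ by at least $e^\kappa$.
\end{proof}

\subsection{Contact at a return}
At most returns, the two propagated Lagrangians are tangent to high order.

\begin{lemma}\label{JETS}
There is a Borel set $E\subset E_t$ with $\Vol(E)\ge\frac12t^{-4}$ on which $\Phi_t$ is injective, and such that at each point of $E$ the derivatives of order at most $K$ of $\ell_s^+$ and of $\ell_s^-\circ\Phi_t$ differ negligibly, for all $0\le s\le t$.
\end{lemma}

\begin{proof}
The difference of covectors $F=G^t\circ\ell-\ell\circ\Phi_t$ is $O(e^{-mt})$ on $E_t$, and its derivatives of any fixed order are $O(e^{Ct})$. Suppose that $\eta$ is negligible and $|\partial^2\psi|\le e^{Ct}$. If a cube of side $\eta^{1/2}$ contains a point where $|\partial\psi|\ge\eta^{1/3}$, then one partial derivative of $\psi$ has size at least $c\eta^{1/3}$ on the whole cube. So $\{|\psi|\le\eta\}$ occupies a fraction $O(\eta^{1/6})$ of it. Apply this successively to the components of $F,\partial F,\dots,\partial^{K-1}F$. After removing a set of negligible volume from $E_t$, all derivatives of $F$ of order at most $K$ are negligible. Composing with $G^{s-t}$ gives the assertion on derivatives.

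If $x,x'\in E_t$ and $\Phi_tx=\Phi_tx'$, then $G^t\ell(x)$ and $G^t\ell(x')$ are negligibly close, and hence so are $x$ and $x'$. Since $J_t(x)\ge t^{-4}$, the map $\Phi_t$ is injective on a ball of radius $e^{-Ct}$ about $x$. Thus $x=x'$.
\end{proof}

From now on, \emph{when an object with superscript $-$ is applied to $x\in E$, we identify $x$ with $\Phi_t(x)$}. Let $\nu$ be normalized volume on $E$. Under either identification it is a probability measure on $\bcal'$, and by Lemma \ref{JETS} and the bound $J_t\ge t^{-4}$,
\begin{equation}\label{DENSITY}
\nu\le2t^8\Vol.
\end{equation}

If $n_-=0$, then $J_t\ge ce^{\kappa t}$ on $E$, and injectivity gives $\Vol(E)=O(e^{-\kappa t})$. If $n_+=0$, the same argument for the inverse map gives $J_t=O(e^{-\kappa t})$ on $E$. Both are impossible. We may therefore assume $n_+,n_-\ge1$.

\subsection{The Hessian at intermediate times}
The bundles $E^u$ and $E^s$ are the graphs of symmetric operators $U^+$ and $U^-$ on the orthogonal complement of the velocity. These are $\theta$-H\"older continuous for some $\theta\in(0,1)$, and $U^+-U^-$ is positive definite (Section \ref{ANOSOVAPP}). Put
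$$\tau=\lceil C_1\log t\rceil,\qquad I=\Z\cap[\tau,t-\tau],\qquad\delta_t=e^{-\kappa\tau},$$
with $C_1$ to be chosen. For $x\in E$ and $s\in I$, let $W^\pm\subset TM$ be the projection of the tangent space at $\ell_s^\pm x$ to the image of the $\pm$disc through $x$.

\begin{lemma}\label{SPLIT}
Let $x\in E$ and $s\in I$. The map $\ell_s^\pm$ carries a neighborhood of $x$ onto the graph of the differential of a function, which we again call $u$. The derivatives of order $1,\dots,K$ at the base point are the same for the two signs, up to a negligible error. The Hessian $S=\nabla^2u$ there is bounded, the sum $W^+\oplus W^-\oplus\R\nabla u$ is uniformly transversal, and
\begin{equation}\label{ANNIHILATE}
|(S-U^\pm)w|\le C\delta_t|w|,\qquad w\in W^\pm.
\end{equation}
If $x'\in E$ and $d(\ell_s^+x,\ell_s^+x')\le r$, then in local coordinates
\begin{equation}\label{WLIP}
d(W^\pm(x),W^\pm(x'))\le C(|S(x)-S(x')|+r^\theta+\delta_t).
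\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{JETS}, the Lagrangian subspace $dG^sV$ is, up to a negligible error, the sum of the tangent spaces to the two discs. These are $O(\delta_t)$-close to subspaces of $E^u$ and of $E^s$.

A Lagrangian subspace which is exactly the sum of an unstable and a stable subspace contains no nonzero vertical vector. Indeed such a vector would be $(w,U^+w)-(w,U^-w)$ with both terms in the subspace. Their symplectic product $\langle(U^+-U^-)w,w\rangle$ must vanish, so $w=0$. By compactness, $dG^sV$ is uniformly transversal to the vertical. This gives the graph property, the bound on $S$, and \eqref{ANNIHILATE}. The agreement of derivatives follows from Lemma \ref{JETS}.

Finally, \eqref{ANNIHILATE} shows that $(U^+-U^-)^{-1}(S-U^-)$ is, up to $O(\delta_t)$, the identity on $W^+$ and zero on $W^-$. This implies the transversality and \eqref{WLIP}.
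\end{proof}

\section{A thick set of returns}\label{THICKSECT}

The set $E$ may have density only $t^{-4}$. We now find a time near which this loss is not felt. Put $L=\lfloor t^{1/4}\rfloor$. Let $C_*$ be a large constant depending on $K$ and $K'$; all radii used later exceed $e^{-C_*t}$.

\begin{proposition}\label{THICK}
There are a constant $r_0>0$, an integer $s_0\in[t/3,2t/3]$, a Borel set $E'\subset E$ with $\nu(E')\ge1-Ct^{-1/4}$, and probability measures $\mu^\pm$ on $\bcal'$, with the following properties.
\begin{enumerate}
\item[(a)] Let $x\in E'$, $s\in I$ and $r=2^{-j}\in[e^{-C_*t},r_0]$, and put $\varpi=|s-s_0|+j$. The $d_s^\pm$-neighborhood of $E'\cap B_s^\pm(x,r)$ of radius $re^{-\kappa L/4}$ has volume at least $\varpi^{-36}\Vol B_s^\pm(x,r/2)$.
\item[(b)] Let $|s-s_0|\le L/2$. The measure $\mu^\pm$ has constant density on $B_s^\pm(x,r_0)$ for each $x\in E'$. If $Z$ is a Borel set and $Z^*$ is its $d_s^\pm$-neighborhood of radius $e^{-\kappa L/3}$, then
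\begin{equation}\label{COMPARE}
\mu^\pm(Z)\le\nu(Z^*)+Ct^{-1/4},\qquad\nu(Z)\le\mu^\pm(Z^*)+Ct^{-1/4}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{(1) Choice of the time.}
Embed $S^*M$ in a Euclidean space, and let $\pcal$ be the partition induced by a cubic grid of small fixed mesh. By averaging over translates of the grid, we may assume that outside a set of $\nu$-measure $O(1/t)$, all the points $\ell_s^\pm x$ with $s\in\Z\cap[0,t]$ are at distance more than $t^{-2}$ from the walls.

Let $\qcal_s^+$ be the partition of $\bcal'$ generated by the $+$slabs and by $(\ell_{s'}^+)^{-1}\pcal$ for integers $0\le s'\le s$. Define $\qcal_s^-$ in the same way, using the $-$slabs and $s\le s'\le t$. Let $p_s^\pm$ be equal to $\nu(A)/\Vol(A)$ on each cell $A$ of $\qcal_s^\pm$. The entropies $\int\log p_s^\pm\,d\nu$ are monotone in $s$, and by \eqref{DENSITY} they lie in $[-C,C\log t]$. So there is $s_0\in[t/3,2t/3]$ such that both vary by at most $t^{-1/2}$ on $[s_0-L,s_0+L]$.

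Call the cells of $\qcal^\pm_{s_0\mp L}$ \emph{coarse} and those of $\qcal^\pm_{s_0\pm L}$ \emph{fine}, and denote the corresponding densities by $p_c^\pm$ and $p_f^\pm$. The increment of entropy is the relative entropy of $p_f^\pm$ with respect to $p_c^\pm$. Pinsker's inequality gives
\begin{equation}\label{PINSKER}
\|p_f^\pm-p_c^\pm\|_{L^1}\le Ct^{-1/4}.
\end{equation}
Set $\mu^\pm=p_c^\pm\Vol$. For $|s-s_0|\le L/2$, Lemma \ref{CONTRACT} shows that fine cells have $d_s^\pm$-diameter less than $e^{-\kappa L/3}$. Applying \eqref{PINSKER} to the union of the fine cells that meet $Z$ gives \eqref{COMPARE}.

Let $E_0$ consist of the points of $E$ which stay away from the walls as above and satisfy $p_f^\pm\le2p_c^\pm$ for both signs. Then $\nu(E_0)\ge1-Ct^{-1/4}$. For $x\in E_0$, $|s-s_0|\le L/2$ and $r_0\le\epsilon_0$, Lemma \ref{CONTRACT} shows that $B_s^\pm(x,r_0)$ lies in one coarse cell. So (b) holds for any $E'\subset E_0$.

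\medskip\noindent\textbf{(2) Pruning.}
Consider the finitely many indices $(\pm,s,j)$ occurring in (a). Choose $r_0$ so small that the sum of $\varpi^{-3}$ over all indices is at most $\frac12$. Call an index \emph{near} if $\varpi\le cL$ and \emph{far} otherwise. Here $c\le\frac12$ is so small that $e^{-\kappa L/3}\le re^{-\kappa L/4}$ for near indices. Let $\mu$ denote $\mu^\pm$ for a near index and $\Vol$ for a far one.

Start with $F=E_0$. Whenever there are an index and a point $x\in F$ with
$$\nu(F\cap B_s^\pm(x,r))<\varpi^{-3}\mu(B_s^\pm(x,r/2)),$$
remove $B_s^\pm(x,r)$ from $F$. The centers $x_i$ used for a given index are $r$-separated, so the process stops. Let $E'$ be the final set and put $\omega=1-\nu(E')$.

For a given index the balls $B_s^\pm(x_i,r/2)$ are disjoint. If $Z$ is their union, the mass removed for this index is at most $\varpi^{-3}\mu(Z)$. The far indices therefore remove $O(1/L)$ in total. For a near index, $Z^*$ does not meet $E'$, so $\mu(Z)\le\omega+Ct^{-1/4}$ by \eqref{COMPARE}. Altogether $\omega\le Ct^{-1/4}+\frac12\omega$, which is the required bound on $\nu(E')$.

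\medskip\noindent\textbf{(3) Proof of (a).}
For every $x\in E'$ and every index we now have
$$\nu(E'\cap B_s^\pm(x,r))\ge\varpi^{-3}\mu(B_s^\pm(x,r/2)).$$
For a far index, $t\le C\varpi^4$, and (a) follows from \eqref{DENSITY}. For a near index the right side equals $\varpi^{-3}p_c^\pm(x)\Vol B_s^\pm(x,r/2)$. The left side is at most $2p_c^\pm(x)$ times the volume of the union of the fine cells meeting $E'\cap B_s^\pm(x,r)$. This union lies in the neighborhood described in (a).
\end{proof}

\section{Regularity of the wave fronts}\label{REGULARITY}

In this section we bound the derivatives of $u$ along the discs through points of $E'$. The argument is an induction on the scale.

\subsection{Plaques}
Fix $x\in E$, $s\in I$ and a sign. Use normal coordinates $z$ centered at $\pi\ell_s^\pm x$, and let $u_2$ be the quadratic Taylor polynomial of $u$ at $z=0$.

\begin{definition}\label{REGDEF}
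We say that $x$ is $(\pm,s,\rho)$-regular if the image under $\ell_s^\pm$ of the $\pm$disc through $x$ contains a neighborhood of $\ell_s^\pm x$, called the \emph{plaque}, with the following properties.
\begin{enumerate}
\item[(i)] It projects diffeomorphically onto a graph
$$\{z=\rho(\zeta+Y_0(\zeta)):\ \zeta\in W^\pm,\ |\zeta|\le1\},\qquad Y_0(\zeta)\perp W^\pm.$$
\item[(ii)] At each of its points, $\ell_s^\pm$ locally parametrizes the graph of a differential $du$. For $1\le j\le K$, let $Y_j(\zeta)$ be the value of $\rho^{j-2}\partial_z^j(u-u_2)$ at the point with parameter $\zeta$.
\item[(iii)] The function $Y=(Y_0,Y_1,\dots,Y_K)$ satisfies $\|Y\|_{C^{K'}}\le1$.
\end{enumerate}
\end{definition}

Note that $Y_0,\partial Y_0,Y_1,Y_2$ vanish at $\zeta=0$. By Lemma \ref{SPLIT} and the exponential bounds on the derivatives of the flow, every $x\in E$ is
\begin{equation}\label{TRIVIAL}
(+,s,\rho)\text{-regular for }\rho\le e^{-Cs},\qquad(-,s,\rho)\text{-regular for }\rho\le e^{-C(t-s)}.
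\end{equation}
Given $\rho_*>0$, put
$$\rho(s)=\rho_*(L_0+|s-s_0|)^{-q}.$$
Let $\hcal(\rho_*)$ be the statement that every $x\in E'$ is $(\pm,s,\rho(s))$-regular for both signs and all $s\in I$.

\begin{proposition}\label{REGULAR}
For suitable constants $K',C_1,q,L_0,\rho_0$ and all large $t$, the statement $\hcal(\rho_0)$ holds.
\end{proposition}

By \eqref{TRIVIAL}, $\hcal(\rho_*)$ holds for some $\rho_*=2^{-j}\rho_0\ge e^{-Ct}$. It is therefore enough to prove that $\hcal(\rho_*)$ implies $\hcal(2\rho_*)$ when $e^{-Ct}\le\rho_*\le\rho_0$. We assume $\hcal(\rho_*)$ in what follows.

We take $L_0$ so large in terms of $q$ that $\rho(s)\le e^{\kappa|s-s'|/2}\rho(s')$. We take $q$ so large in terms of $C_1$ that, near the endpoints of $I$, $\rho(s)$ is smaller than any fixed power of $e^{-\tau}$ that we need. The constants in the next two lemmas do not depend on $C_1,q,L_0,\rho_*$.

\subsection{Flatness}
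Fix $x\in E'$ and $s\in I$, and write $\rho=\rho(s)$. Call a parameter $\zeta$ on the $\pm$plaque of $x$ \emph{occupied} if the corresponding point of the disc has the same coordinate $y_\pm$ as some $x'\in E'$ in the slab of $x$. The derivatives of $u$ and the tangent space of the plaque at $\zeta$ then differ negligibly from those at $x'$. We call a quantity \emph{small} if it is bounded by
\begin{equation}\label{SMALL}
C\varpi_s^C(\rho^\theta+\delta_t)^c,\qquad\text{where }\ \varpi_s=|s-s_0|+\log(1/\rho).
\end{equation}

\begin{lemma}\label{PLAQUE}
\textup{(a)} Let $r\le c\rho$. The part of $B_s^\pm(x,r)$ in the disc through $x$ is mapped by $\ell_s^\pm$ into the part $|\rho\zeta|\le Cr$ of the plaque. On this part the Jacobian of $\zeta\mapsto y_\pm$ varies by a bounded factor, and $d_s^\pm$ is comparable to $\rho|\zeta-\zeta'|$.

\textup{(b)} Let $1\le l\le K'$ and $\|\psi\|_{C^l(|\zeta|\le1)}\le C$. Suppose that $|\psi(\zeta)|\le\varepsilon+C|\zeta|^l$ at all occupied $\zeta$, with $\varepsilon$ small. Then $\partial^i\psi(0)$ is small for all $i<l$.
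\end{lemma}

\begin{proof}
Take the sign $+$.

(a) Let $x'$ lie in the disc and in the ball. By Lemma \ref{CONTRACT}, at each time $s'\in[\tau,s]$ its distance from $x$ is at most $Ce^{-\kappa(s-s')}r$, which is much less than $\rho(s')$. At time $\tau$ the image of the segment from $x$ to $x'$ has length at most $e^{C\tau}\rho(\tau)$, so it lies in the larger plaque provided by \eqref{TRIVIAL}. Hence $\ell_\tau^+x'$ lies in the plaque at time $\tau$. If $\ell_{s'}^+x'$ lies in the plaque at time $s'$, then $G^1$ carries the radial curve joining it to the center to a curve of length much less than $\rho(s'+1)$. This curve must stay in the plaque at time $s'+1$. The first assertion follows by induction.

Curves in the plaque contract under the backward flow, which gives the comparison of distances. The Jacobian is a product of one-step Jacobians, each a Lipschitz function of the point and the tangent space. At time $s'\ge\tau$ these data vary by at most $Ce^{-\kappa(s-s')}r/\rho(s')\le Ce^{-\kappa(s-s')/2}$. Before time $\tau$ they vary by at most $e^{C\tau}\rho(\tau)$. Summing over the steps proves (a).

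(b) We may assume $\rho\le\varepsilon\le1$. Take a dyadic $r$ comparable to $c\rho\varepsilon^{1/l}$, and let $D=\{|\zeta|\le Cr/\rho\}$. The Taylor polynomial $p$ of $\psi$ of degree $l-1$ is $O(\varepsilon)$ at the occupied points of $D$.

A slab is the product of a disc and a cube of negligible size. So by Proposition \ref{THICK}(a) and part (a), the points of $D$ within $Ce^{-\kappa L/4}r/\rho$ of an occupied point fill a fraction at least $c\varpi_s^{-36}$ of $D$. The Remez inequality \eqref{REMEZ} gives
$$\sup_D|p|\le C\varpi_s^{36l}\big(\varepsilon+e^{-\kappa L/4}\sup_D|p|\big).$$
Since $\varpi_s=O(t)$, the last term can be absorbed. Hence $|\partial^ip(0)|\le C\varpi_s^{36l}\varepsilon^{1-i/l}$, which is small for $i<l$.
\end{proof}

The next lemma uses both families of discs. It is a quantitative form of the fact that a function whose Hessian is everywhere an orthogonal projection is quadratic.

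\begin{lemma}\label{FLAT}
For every $x\in E'$, every $s\in I$ and both signs, $\partial^iY(0)$ is small for all $i<K'$.
\end{lemma}

\begin{proof}
For $j\ge3$, the tensor $Y_j(0)=\rho^{j-2}\partial^ju(0)$ is the same for the two signs, up to a negligible error. Differentiating $|du|^2=1$ a total of $j-1$ times, and using Definition \ref{REGDEF}, we get
\begin{equation}\label{EIKONAL}
Y_j(0)(\nabla u,\cdot,\dots,\cdot)=O(\rho),\qquad3\le j\le K.
\end{equation}

\noindent\textbf{(1) Third derivatives.}
Let $\zeta$ be an occupied point on either plaque, corresponding to $x'\in E'$. Then $S(x')-S(x)=Y_2(\zeta)+O(\rho)$ and $Y_2(\zeta)=O(|\zeta|)$. Put $e=\rho^\theta+\delta_t$. Let $w_1,w_2\in W^+(x)$ be unit vectors. By \eqref{WLIP} there are $w_i'\in W^+(x')$ with $|w_i-w_i'|\le C(|\zeta|+e)$. The symmetric form $A=S(x')-U^+(x')$ annihilates $w_1',w_2'$ up to $O(\delta_t)$, by \eqref{ANNIHILATE}. So
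$$A(w_1,w_2)=A(w_1-w_1',w_2-w_2')+O(e)=O(|\zeta|^2+e).$$
Using \eqref{ANNIHILATE} at $x$ and the H\"older continuity of $U^+$, we obtain
$$Y_2(\zeta)(w_1,w_2)=O(|\zeta|^2+e).$$
The same holds for $w_1,w_2\in W^-(x)$.

Apply Lemma \ref{PLAQUE}(b) with $l=2$ on both plaques. We find that $Y_3(0)(w_0,w_1,w_2)$ is small whenever $w_0\in W^+\cup W^-$ and $w_1,w_2$ lie in the same one of these two spaces. Among any three vectors of $W^+\cup W^-$, two lie in the same space. Since $Y_3(0)$ is symmetric, this and \eqref{EIKONAL} show that $Y_3(0)$ is small.

\medskip\noindent\textbf{(2) Higher derivatives.}
Suppose that $3\le j\le K$ and that $Y_j(0)$ is small for every $x\in E'$. A change of normal coordinates adds to $\rho^{j-2}\partial^ju$ only lower order terms of size $O(\rho)$. So $Y_j$ is small at all occupied points of both plaques of $x$. By Lemma \ref{PLAQUE}(b), $\partial^iY_j(0)$ is small for $i<K'$.

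If $j<K$, then $\partial Y_j(0)$ is the contraction of $Y_{j+1}(0)$ with $W^\pm$. Taking both signs and using \eqref{EIKONAL}, we see that $Y_{j+1}(0)$ is small. By induction the lemma holds for $Y_3,\dots,Y_K$.

\medskip\noindent\textbf{(3) The remaining components.}
The identity $\partial Y_j=Y_{j+1}\cdot(\mathrm{Id}+\partial Y_0)$ gives the assertion for $Y_2$ and then for $Y_1$. In particular $|Y_2(\zeta)|\le\varepsilon+C|\zeta|^{K'}$ with $\varepsilon$ small. By \eqref{WLIP}, $|\partial Y_0|\le C(|Y_2|+e)$ at occupied points. Lemma \ref{PLAQUE}(b), applied to $\partial Y_0$ with $l=K'-1$, completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{REGULAR}}\label{DOUBLING}
Let $N$ be a large integer, and take $L_0$ so large that $\rho(s)$ and $\rho(s-N)$ differ by a factor at most $2$. We show that each $x\in E'$ is $(+,s,2\rho(s))$-regular. For $s<\tau+N$ this follows from \eqref{TRIVIAL}. Otherwise put $\rho=\rho(s-N)$, let $Y$ describe the plaque at time $s-N$, and let $\varepsilon$ be the bound given for it by Lemma \ref{FLAT}.

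At both times $s-N$ and $s$, use on $T^*M$ the coordinates $\rho^{-1}(z,\xi-du_2(z))$. In these coordinates, the homogeneous extension of $G^N$ equals a linear map $A$ up to an error $O_N(\rho)$ in $C^{K+K'}$ on bounded sets. The map $A$ preserves the horizontal subspace and carries $W^+$ at time $s-N$ to $W^+$ at time $s$. Since the Hessians are bounded,
$$\|A^{\pm1}\|\le Ce^{\Lambda N},\qquad\|(A|_{W^+})^{-1}\|\le Ce^{-\kappa N}.$$

The pair $(\zeta,Y(\zeta))$ records a point of the Lagrangian together with a jet at that point. Its image at time $s$, measured at the scale $\rho$, is
\begin{equation}\label{TRANSFORM}
(\wt\zeta,\wt Y)=(A\zeta,0)+F(Y(\zeta))+O_N(\rho).
\end{equation}
Here $F$ describes the action of $A$ on jets of graphs, and the error is measured in $C^{K'}$. The map $F$ is rational, independent of $\zeta$, and $F(0)=0$. Its denominators are powers of $\det(A_{11}+A_{12}Y_2)$, where $A_{11},A_{12}$ are the upper blocks of $A$. Cauchy's estimates therefore give a constant $B$, depending only on $K$ and $(M,g)$, such that
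$$|\partial^iF|\le C_ie^{iBN}\quad\text{on }\{|Y|\le ce^{-BN}\},\qquad i\ge1.$$
We fix $K'\ge3$ with $\kappa K'\ge B+1$.

Use $\omega=A\zeta$, $|\omega|\le8$, as the parameter, so that $|\zeta|\le Ce^{-\kappa N}$. By Lemma \ref{FLAT} and Taylor's formula, $|\partial^iY(\zeta)|\le C(\varepsilon+|\zeta|^{K'-i})$ for $i\le K'$. Hence
$$\|Y\circ A^{-1}\|_{C^{K'}(|\omega|\le8)}\le C(\varepsilon+e^{-\kappa K'N}),$$
with $C$ independent of $N$. By \eqref{TRANSFORM} and the chain rule,
\begin{equation}\label{GAIN}
\|(\wt\zeta-\omega,\wt Y)\|_{C^{K'}(|\omega|\le8)}\le Ce^{-N}+O_N(\varepsilon+\rho).
\end{equation}
If the right side is small enough, then $\wt Y$ is a function of $\wt\zeta$ on $\{|\wt\zeta|\le4\}$, with $C^{K'}$ norm as small as we wish. Passing from the scale $\rho$ to the scale $2\rho(s)\in[\rho,4\rho]$ costs only a constant factor. So $x$ is $(+,s,2\rho(s))$-regular. The sign $-$ is symmetric.

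It remains to make the right side of \eqref{GAIN} small. First fix $N$ large. In \eqref{SMALL} we have $\varpi_s=O(t)$, so the contribution of $\delta_t$ tends to zero if $C_1$ is large. We also have $|s-s_0|\le\rho(s)^{-1/q}$, so the contribution of $\rho^\theta$ is bounded by a positive power of $\rho$ if $q$ is large. Finally choose $L_0$ large and $\rho_0$ small. \qed

\section{Geodesic quadrilaterals: proof of Theorem \ref{RETURNS}}\label{QUAD}

From now on $\rho(s)=\rho_0(L_0+|s-s_0|)^{-q}$, and we fix
\begin{equation}\label{KDEF}
K=\lceil26\Lambda^2/\kappa^2\rceil.
\end{equation}
All radii, and all differences $s-s_0$, in this section are independent of $t$. Negligible errors therefore tend to zero and will not be displayed.

\subsection{Filling the plaques}
Most plaques contain no gaps.

\begin{lemma}\label{GAPS}
Fix a sign, the difference $s-s_0$, and radii $0<r'<r\le c\rho(s)$. Let $F\subset E'$ satisfy $\nu(F)\to1$ as $t\to\infty$. There is $F'\subset F$ with $\nu(F')\to1$ such that $F$ meets $B_s^\pm(x',r')$ whenever $x\in F'$ and $x'\in B_s^\pm(x,r)$.
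\end{lemma}

\begin{proof}
Choose a maximal $4r$-separated family $\{x_i\}$ among the points of $F$ for which the conclusion fails, with corresponding points $x_i'$. The balls $B_s^\pm(x_i',r'/2)$ are disjoint. If $Z$ is their union, then $Z^*$ does not meet $F$, so $\mu^\pm(Z)\to0$ by \eqref{COMPARE}. By Proposition \ref{THICK}(b) and Lemma \ref{PLAQUE}(a),
$$\nu\Big(\bigcup_iB_s^\pm(x_i,4r)\Big)\le\sum_i\mu^\pm(B_s^\pm(x_i,5r))+o(1)\le C(r/r')^n\mu^\pm(Z)+o(1)\to0.$$
Remove these balls from $F$.
\end{proof}

\subsection{Small quadrilaterals}
The bounds on the derivatives force small quadrilaterals to close up to high order.

\begin{lemma}\label{CLOSE}
Let $\sigma\le c\rho(s)^K$ and $x,x',x''\in E'$, with $x'\in B_s^-(x,\sigma)$ and $x''\in B_s^+(x,\sigma)$. There are points $v'$ on the $+$plaque of $x'$ and $v''$ on the $-$plaque of $x''$, at distance $O(\sigma)$ from the centers of these plaques, with $d(v',v'')\le\sigma^{K-2}$.
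\end{lemma}

\begin{proof}
Use normal coordinates at $\pi\ell_s^+x$. Let $p$ be the Taylor polynomial of $u$ there, of degree $K-1$, normalized by $p(0)=0$. Put $\rho=\rho(s)$ and $\Delta_j=\partial^j(u-p)$. On all the plaques involved, $|\Delta_K|\le C\rho^{2-K}$.

Along a curve $z(\cdot)$ in a plaque, $\dot\Delta_j=\Delta_{j+1}\dot z$ for $1\le j<K$. The contact form vanishes on the plaque, so $du(\dot z)=0$ and $\dot p=-\Delta_1\dot z$. We integrate these equations along the $-$plaque of $x$ to $x'$, and then along the $+$plaque of $x'$. We do the same along the $+$plaque of $x$ to $x''$, and then along the $-$plaque of $x''$. At each corner the derivatives of $u$ agree, by Lemma \ref{SPLIT}. It follows that on the $+$plaque of $x'$ and the $-$plaque of $x''$, within $O(\sigma)$ of the centers,
\begin{equation}\label{TAYLOR}
|p|\le C\rho^{2-K}\sigma^K,\qquad|du-dp|\le C\rho^{2-K}\sigma^{K-1}.
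\end{equation}

By \eqref{WLIP} and Definition \ref{REGDEF}, these two pieces project to graphs of small slope over $W^+(x)$ and $W^-(x)$. Their projections along $\nabla u(0)$ to $W^+(x)\oplus W^-(x)$ therefore intersect, at distance $O(\sigma)$ from the origin. Let $v',v''$ be the corresponding points. Their base points differ by a multiple of $\nabla u(0)$, and the derivative of $p$ in this direction is close to $1$. By \eqref{TAYLOR}, first the base points and then the covectors differ by $O(\rho^{2-K}\sigma^{K-1})$.
\end{proof}

\subsection{A large quadrilateral}
For $x\in\bcal'$ let $\gamma_x(s)$ denote a lift to $\wt M$ of the geodesic $s\mapsto\pi\ell^\pm_{s_0+s}x$. For $x\in E'$ the two signs give the same geodesic up to a negligible error. Points in a common $+$ball are given lifts which are close in the past, and points in a common $-$ball are given lifts which are close in the future.

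Let $C_0$ be the constant of Lemma \ref{HYP}(a). Fix a large $R$, depending only on $\wt M$, and put $R'=R+C_0+3$. For an integer $N_1$ put $r=c\rho(s_0+N_1)$ and
$$B^+(x,\cdot)=B^+_{s_0-N_1}(x,\cdot),\qquad B^-(x,\cdot)=B^-_{s_0+N_1}(x,\cdot).$$
We can fix $N_1$ so large that, for $x\in E'$,
\begin{equation}\label{PROPER}
x'\in B^\pm(x,r)\ \text{ and }\ d(\gamma_x(0),\gamma_{x'}(0))\le R'\quad\Longrightarrow\quad x'\in B^\pm(x,r/2).
\end{equation}
Indeed, for the sign $+$, Lemma \ref{HYP}(b) gives $d^+_{s_0-C_{R'}}(x,x')\le\epsilon_0$. Lemma \ref{CONTRACT} then bounds $d^+_{s_0-N_1}(x,x')$ by $Ce^{-\kappa(N_1-C_{R'})}$, whereas $r$ decays only polynomially in $N_1$.

By \eqref{PROPER}, a radial path in a plaque of $x$ reaches points $x'$ with $d(\gamma_x(0),\gamma_{x'}(0))=R+\frac12$ before it leaves $B^\pm(x,r/2)$. Here we use that $n_+,n_-\ge1$.

Let $\beta>0$ be small, and put
$$T_1=\Big\lfloor\frac{\log(1/\beta)}{2\Lambda}\Big\rfloor,\qquad T_2=\Big\lceil\frac{3\log(1/\beta)}{\kappa}\Big\rceil,\qquad\sigma=\beta^{\kappa/(3\Lambda)}.$$
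For small $\beta$ we have $\sigma\le c\rho(s_0-T_1)^K$, and \eqref{KDEF} gives
\begin{equation}\label{KGAIN}
e^{\Lambda(T_1+T_2)}\sigma^{K-2}\le\beta^4.
\end{equation}
Fix $r'>0$ with $e^{\Lambda(N_1+T_2)}r'\le\beta^4$. Apply Lemma \ref{GAPS} to $E'$ with the balls $B^+$, obtaining a set $F_1$. Then apply it to $F_1$ with the balls $B^-$, obtaining a set $F_2$. For large $t$ we can choose $x_0\in F_2$.

Following a radial path in the $-$plaque of $x_0$, we find $x_1,\dots,x_l\in F_1\cap B^-(x_0,r)$, with $l\le C/\beta$, such that
\begin{equation}\label{XCHAIN}
d^-_{s_0}(x_i,x_{i+1})\le\beta,\qquad d(\gamma_{x_0}(0),\gamma_{x_l}(0))\ge R.
\end{equation}
Using the $+$plaque of $x_0$, we find $z_0\in E'\cap B^+(x_0,r)$ with
\begin{equation}\label{ZSTART}
R\le d(\gamma_{x_0}(0),\gamma_{z_0}(0))\le R+1.
\end{equation}
The next lemma carries $z_0$ along the chain $x_0,\dots,x_l$.

\begin{lemma}\label{TRANSPORT}
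If $\beta$ is small and $t$ is large, there are $z_i\in E'\cap B^+(x_i,r)$, $1\le i\le l$, such that $d(\gamma_{z_i}(T_2),\gamma_{z_{i-1}}(T_2))\le C\beta^3$.
\end{lemma}

Before proving the lemma, we show that it gives the desired contradiction. Put
$$p_0=\gamma_{x_0}(-T_2),\quad p_1=\gamma_{x_l}(-T_2),\quad q_0=\gamma_{x_0}(T_2),\quad q_1=\gamma_{z_0}(T_2).$$
At time $-T_2$, the geodesic $\gamma_{z_0}$ is within distance $1$ of $p_0$, and $\gamma_{z_l}$ is within distance $1$ of $p_1$. At time $T_2$, the geodesic $\gamma_{x_l}$ is within distance $1$ of $q_0$. By Lemma \ref{TRANSPORT}, $\gamma_{z_l}(T_2)$ is within distance $Cl\beta^3\le1$ of $q_1$. Hence
$$d(p_a,q_b)\le2T_2+2\qquad\text{for all }a,b\in\{0,1\}.$$
On the other hand, Lemma \ref{HYP}(a) and its time reversal, together with \eqref{ZSTART} and \eqref{XCHAIN}, give
$$d(q_0,q_1)\ge2T_2+R-C_0,\qquad d(p_0,p_1)\ge2T_2+R-C_0.$$
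The four-point inequality \eqref{FOURPOINT} now yields $2(R-C_0)\le4+2\delta_0$. This is false for large $R$.

\begin{proof}[Proof of Lemma \ref{TRANSPORT}]
Suppose that $z_0,\dots,z_i$ have been found and $i<l$. At time $T_2$, the geodesic $\gamma_{z_i}$ is within distance $1$ of $\gamma_{z_0}$, and $\gamma_{x_i}$ is within distance $1$ of $\gamma_{x_0}$. By \eqref{ZSTART},
$$d(\gamma_{x_i}(T_2),\gamma_{z_i}(T_2))\le2T_2+R+3.$$
Lemma \ref{HYP}(a) gives $d(\gamma_{x_i}(0),\gamma_{z_i}(0))\le R'$. So $z_i\in B^+(x_i,r/2)$, by \eqref{PROPER}.

Go back to the time $s_1=s_0-T_1$. By \eqref{XCHAIN} and Lemma \ref{CONTRACT},
$$d^-_{s_1}(x_i,x_{i+1})\le Ce^{\Lambda T_1}\beta<\sigma,\qquad d^+_{s_1}(x_i,z_i)\le Ce^{-\kappa(T_1-N_1)}<\sigma.$$
Lemma \ref{CLOSE} provides $v'=\ell_{s_1}^+z'$ on the $+$plaque of $x_{i+1}$ and $v''$ on the $-$plaque of $z_i$. All these points lie in one small ball at time $s_1$, so our choices of lifts are consistent.

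By \eqref{KGAIN}, the orbits of $v'$ and $v''$ stay within $C\beta^4$ of each other up to time $s_0+T_2$. The orbit of $v''$ approaches that of $z_i$ at the rate $C\sigma e^{-\kappa(s-s_1)}$. Therefore
$$d(\gamma_{z'}(T_2),\gamma_{z_i}(T_2))\le C\beta^3.$$
For $s_1\le s\le s_0-N_1$, comparing $z'$ in turn with $z_i$, $x_i$ and $x_{i+1}$ gives
$$d(\ell_s^+z',\ell_s^+x_{i+1})\le C\sigma+r/2+\sigma\le3r/4.$$
For $s\le s_1$ this distance is $O(\sigma)$. So $z'$ has distance at most $3r/4$ from $x_{i+1}$ for the metric $d^+_{s_0-N_1}$.

Since $x_{i+1}\in F_1$, there is $z_{i+1}\in E'\cap B^+(z',r')$. It lies in $B^+(x_{i+1},r)$, and by the choice of $r'$ its geodesic is within $C\beta^4$ of $\gamma_{z'}$ at time $T_2$.
\end{proof}

This completes the proof of Theorem \ref{RETURNS}, and with it the proofs of Theorems \ref{CORR} and \ref{MAIN}.

\section{Appendix}

\subsection{Background on Anosov metrics}\label{ANOSOVAPP}
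Let $M$ be closed with Anosov geodesic flow. We use the following classical facts; see \cite{Kn02} for a survey.
\begin{itemize}
\item $M$ has no conjugate points \cite{Kl74}, so all geodesics of $\wt M$ are minimizing.
\item $E^u$ and $E^s$ are the graphs of symmetric operators $U^+$ and $U^-$, with $U^+-U^-$ positive definite \cite{Eb73}. These bundles are H\"older continuous \cite[Section 19.1]{KH95}.
\item $\wt M$ is Gromov hyperbolic, and two unit speed geodesics of $\wt M$ which stay at bounded distance for all times differ by a translation of time \cite{Kl74,Ru94}.
\end{itemize}
Hyperbolicity means that for some $\delta_0$ and any four points,
\begin{multline}\label{FOURPOINT}
d(p_0,p_1)+d(q_0,q_1)\\
\le\max\{d(p_0,q_0)+d(p_1,q_1),\ d(p_0,q_1)+d(p_1,q_0)\}+2\delta_0.
\end{multline}
Equivalently, the Gromov product $(a|b)_p=\frac12(d(a,p)+d(b,p)-d(a,b))$ satisfies $(a|c)_p\ge\min\{(a|b)_p,(b|c)_p\}-\delta_0$.

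\begin{lemma}\label{HYP}
Let $\gamma,\gamma'$ be unit speed geodesics of $\wt M$, and let $T>0$.

\textup{(a)} There is $C_0$, depending only on $\wt M$, such that if $d(\gamma(-T),\gamma'(-T))\le1$, then
$$d(\gamma(0),\gamma'(0))\le\max\{0,\ d(\gamma(T),\gamma'(T))-2T\}+C_0.$$

\textup{(b)} For each $R$ there is $C_R$ with the following property. If $d(\gamma(-T),\gamma'(-T))\le\epsilon_0/4$ and $d(\gamma(0),\gamma'(0))\le R$, then $d(\dot\gamma(s),\dot\gamma'(s))\le\epsilon_0/2$ for $-T+C_R\le s\le-C_R$.
\end{lemma}

\begin{proof}
(a) Take Gromov products at $p=\gamma(-T)$. Both $(\gamma(0)|\gamma(T))_p$ and $(\gamma'(0)|\gamma'(T))_p$ are at least $T-1$. Moreover
$$(\gamma(T)|\gamma'(T))_p\ge2T-\tfrac12-\tfrac12d(\gamma(T),\gamma'(T)),\qquad(\gamma(0)|\gamma'(0))_p\le T+\tfrac12-\tfrac12d(\gamma(0),\gamma'(0)).$$
Apply the inequality for Gromov products twice.

(b) By hyperbolicity, $d(\gamma(s),\gamma'(s))\le2R+C$ on $[-T,0]$. If the assertion fails, there are counterexamples at times $s$ whose distance from both endpoints tends to infinity. Translate them by deck transformations and pass to a limit. We obtain two complete geodesics at bounded distance, so they differ by a time shift $a$, and $|a|\ge\epsilon_0/2$. But the distances from $\gamma(-T)$ to $\gamma(s)$ and to $\gamma'(s)$ differ by at most $\epsilon_0/4$. This forces $|a|\le\epsilon_0/4$, a contradiction.
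\end{proof}

\subsection{The Remez inequality}
Let $p$ be a polynomial of degree at most $l$ on $\R^d$, let $D$ be a ball, and let $Z\subset D$ have positive measure. Then \cite{BG73}
\begin{equation}\label{REMEZ}
\sup_D|p|\le\Big(\frac{4d\,\Vol(D)}{\Vol(Z)}\Big)^l\sup_Z|p|.
\end{equation}

\end{document}
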